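\documentclass[10pt,letterpaper]{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.2em,itemsep=2pt,topsep=4pt}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}

\title{A proof of Sumner's universal tournament conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Sumner conjectured that, for $n\ge2$, each tournament of order $2n-2$ contains all oriented trees of order $n$. K\"uhn, Mycroft and Osthus confirmed this for sufficiently large $n$, while the best bound known to hold for all $n$ was $\lceil(18n-23)/7\rceil$, due to Ai and Lian. We prove the conjecture for every $n\ge2$. The proof is an elementary induction. It combines median orders with a lemma that embeds a branch of the tree with its root in any sufficiently large prescribed set.
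\end{abstract}

\section{Introduction}

A tournament is a digraph with exactly one arc between any two vertices. For $n\ge2$, denote by $f(n)$ the smallest order at which a tournament must contain all oriented trees on $n$ vertices. A regular tournament of order $2n-3$ has no vertex of outdegree $n-1$, so $f(n)\ge2n-2$. Sumner's universal tournament conjecture (see~\cite{RW}) is that equality always holds.

H\"aggkvist and Thomason~\cite{HaT} showed that $f$ is linear. The constant was lowered by Havet~\cite{Havet}, by Havet and Thomass\'e~\cite{HT}, who introduced median orders to the problem, and by El Sahili~\cite{ES}, who reached $3n-3$. Dross and Havet~\cite{DH} obtained $\lceil21n/8-47/16\rceil$, and Ai and Lian~\cite{AL} recently obtained $\lceil(18n-23)/7\rceil$. K\"uhn, Mycroft and Osthus~\cite{KMO} used the regularity lemma to settle the conjecture for sufficiently large $n$, and Benford and Montgomery~\cite{BM1,BM2} gave stronger bounds in terms of the number of leaves. For all $n$, the conjectured bound is known for several classes, including arborescences~\cite{HT} and trees with at most $n/3$ leaves~\cite{DH}. For antidirected trees it follows from the directed form of the recently proved Erd\H os--S\'os conjecture~\cite{RS}.

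We prove the conjecture in full.

\begin{theorem}\label{thm:main}
For every $n\ge2$, every tournament on $2n-2$ vertices contains every oriented tree on $n$ vertices. Hence $f(n)=2n-2$.
\end{theorem}

We study a minimal counterexample. By minimality, any smaller tree on $m\ge2$ vertices can be placed inside any $2m-2$ vertices of the tournament, but we cannot control the image of its root. To regain control, we split the candidates for the root into those of large outdegree and those of large indegree. The first class is asked to hold only the vertices that have a directed path to the root, and the second only those reachable from the root. One of the two classes is large enough, and every arc leaving the embedded part can then be continued. It follows that a branch $B$ containing at most half of the tree can be rooted in any set of $|B|+e(B)$ vertices, where $e(B)$ is an explicit quantity governed by the leaves of $B$.

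The error $e(B)$ does no harm while at least $e(B)$ other vertices of the tree remain to be embedded, so only the end of the embedding needs care. We root the tree at a centroid and provide for the end either by postponing some leaves or by moving a branch that has already been embedded.

Two ingredients come from earlier work: the greedy embedding along a median order of Havet and Thomass\'e~\cite{HT}, and its sharp analysis for arborescences by Dross and Havet~\cite{DH}. The device of placing a whole subtree in the neighbourhood of its father's image also appears in~\cite{DH,AL}. We do not use the theorem for large $n$.

Section~\ref{sec:prelim} fixes the counterexample and the parameters of a branch. The rooting lemma is proved in Section~\ref{sec:root}, and Section~\ref{sec:start} describes how to begin an embedding. Sections~\ref{sec:source} and~\ref{sec:mixed} treat the two possible types of centroid.

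\section{Preliminaries}\label{sec:prelim}

We write $|H|$ for the order of a tree $H$, and $\|\cF\|$ for the total order of a family $\cF$ of disjoint trees. \emph{Duality} refers to reversing all arcs of both the tree and the tournament. While an embedding is being built, a vertex of the tournament is \emph{used} if it is currently an image, and \emph{free} otherwise.

An ordering $(v_1,\ldots,v_m)$ of a tournament is a \emph{local median order} if, whenever $i<j$, the vertex $v_i$ dominates at least half of $v_{i+1},\ldots,v_j$ and $v_j$ is dominated by at least half of $v_i,\ldots,v_{j-1}$. Any ordering with the maximum number of forward arcs has this property, and the property passes to intervals~\cite{HT}.

Suppose that some vertex of a tree has been sent to $v_i$, and declare this vertex \emph{swept}. An out-neighbour of a swept vertex $a$ is \emph{swept to the right} by sending it to the first free out-neighbour of the image of $a$ that lies to the right of that image. Sweeping to the left is defined dually. The first lemma is~\cite[Theorem~12]{DH}, stated with the procedure used in its proof; see also~\cite[Lemma~2]{AL}.

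\begin{lemma}[Dross and Havet]\label{lem:DH}
Let $C$ be an out-arborescence with $m\ge2$ vertices and $k$ out-leaves, and let $(v_1,\ldots,v_{m+k-1})$ be a local median order of a tournament. Then $C$ can be embedded by sending its root to $v_1$ and sweeping the other vertices to the right in a suitable order.
\end{lemma}

The next lemma is a form of the argument in~\cite{HT}. It allows other vertices to be embedded arbitrarily between the steps of a sweep, provided that no used vertex is released.

\begin{lemma}\label{lem:sweep}
Suppose that a sweep to the right starts at $v_i$ in a local median order $(v_1,\ldots,v_m)$. If fewer than $(m-i)/2$ of the vertices $v_{i+1},\ldots,v_m$ are used, then the image of each swept vertex has a free out-neighbour to its right.
\end{lemma}

\begin{proof}
When a vertex is swept to $v_j$ from a father at $v_h$, all out-neighbours of $v_h$ among $v_{h+1},\ldots,v_j$ are used, and there are at least $(j-h)/2$ of them. By induction, if $v_j$ is the image of a swept vertex, then at least $(j-i)/2$ of $v_{i+1},\ldots,v_j$ are used. So fewer than $(m-j)/2$ vertices to the right of $v_j$ are used, whereas $v_j$ dominates at least $(m-j)/2$ vertices to its right.
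\end{proof}

From now on we suppose that Theorem~\ref{thm:main} is false. Choose a counterexample consisting of a tree $A$ on $n$ vertices and a tournament $T$ on $2n-2$ vertices, with $n$ minimum and, subject to this, with as few non-leaf vertices in $A$ as possible. Clearly $n\ge3$. Put $t=n-1$, so that $|T|=2t$, and fix a local median order $(v_1,\ldots,v_{2t})$ of $T$. By Lemma~\ref{lem:sweep}, a sweep to the right from $v_1$, or to the left from $v_{2t}$, never gets stuck during an embedding of $A$.

If $p$ and $b$ are adjacent in $A$, the component $B$ of $A-p$ containing $b$ is a \emph{branch at $p$}, with \emph{root} $b$ and \emph{father} $p$. It is an \emph{out-branch} if $p\to b$ and an \emph{in-branch} otherwise; this is its \emph{direction}. It is \emph{trivial} if $|B|=1$. To \emph{pack} an out-branch is to embed all of it among the free out-neighbours of the image of its father, and dually for an in-branch. By the minimality of $n$, a branch $P$ can be packed whenever there are $|P|+\max\{|P|-2,0\}$ such neighbours. Consequently, a family $\cF$ of branches with the same father and direction, each of order at most $\ell$, can be packed into $\|\cF\|+\ell$ neighbours, and in particular into $2\|\cF\|$ neighbours.

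The \emph{core} $C(B)$ of an out-branch $B$ is the out-arborescence formed by the vertices reachable from its root. The core of an in-branch is defined dually. The components of $B-C(B)$ are the \emph{hanging branches} of $B$; their direction is opposite to that of $B$. A \emph{stub} is a vertex of $C(B)$ that has no child in $C(B)$ and is not a leaf of $A$. Every stub is the father of a hanging branch. Let $\lambda(B)$ be the number of leaves of $A$ in $C(B)$, and let $\mu(B)$ be $|B|-|C(B)|$ minus the number of stubs. Thus $\mu(B)\ge0$. Define
\[
 \gamma(B)=\lambda(B)-\mu(B),\qquad \kappa(B)=\lambda(B)+\mu(B).
\]

A \emph{piece} $H$ consists of a vertex of $A$, its root, together with some of the branches at that vertex. Every branch is a piece. Summing over the branches $P$ at the root of $H$ that belong to $H$, set
\[
 \Gamma(H)=\sum_P\gamma(P),\qquad K(H)=\sum_P\kappa(P),\qquad e(H)=\max\{\Gamma(H)-1,0\}.
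\]
When we speak of the branches at the root of a piece, we always mean those belonging to the piece. For a branch $B$, let $y(B)$ be the total order of the branches at its root that have the direction of $B$. Let $x(B)$ be the total order of those having the opposite direction, and let $\tau(B)$ be the sum of $\lambda(P)$ over these opposite branches $P$. Thus $|B|=1+x(B)+y(B)$ and $\tau(B)\le x(B)$.

\begin{lemma}\label{lem:facts}
Let $B$ be a branch, and omit the argument $B$ from $\lambda,\mu,\gamma,\kappa,x,y,\tau$.
\begin{enumerate}
\item We have $|\gamma|\le\kappa\le|B|$ and $e(B)\le K(B)<|B|$. Every hanging branch $P$ satisfies $|P|\le\mu+1$.
\item If $y>0$, then $\lambda=\sum\lambda(P)\le y$ and $\mu=x+\sum\mu(P)$, where the sums are over the branches at the root having the direction of $B$. If $y=0<x$, then $\lambda=0$ and $\mu=x-1$.
\item We have $K(B)\le\kappa+1$ and $e(B)\le\min\{\kappa,\lambda+\tau\}$. If $y>0$, then $\Gamma(B)\le\gamma+2x$. Every branch $P$ contained in $B$ satisfies $|P|+K(P)\le|B|+K(B)$.
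\item Suppose that $e(B)>0$ and that $P$ is a hanging branch of $B$. If the father of $P$ is the root of $B$, then $e(B)+e(P)\le\lambda+2\tau$. Otherwise $e(B)+|P|\le\lambda+\tau\le\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (i) and (ii) follow from the definitions; for the bound on $|P|$, note that there are at least as many hanging branches as stubs.

In (iii) we may assume that $B$ is nontrivial. The opposite branches at the root contribute at most $x$ to $K(B)$ and at most $\tau\le x$ to $\Gamma(B)$. Together with (ii), this gives $K(B)\le\kappa+1$ and $\Gamma(B)\le\lambda+\tau$, and also $\Gamma(B)\le\gamma+2x$ when $y>0$. The bounds on $e(B)$ follow. A branch $P$ at the root has $K(P)\le\kappa(P)+1\le K(B)+1$ and $|P|\le|B|-1$. Iterating gives the last assertion of (iii).

For (iv), if $P$ is a branch at the root, then $\Gamma(B)\le\lambda+\tau-\mu(P)$ and $e(P)\le\kappa(P)\le\tau+\mu(P)$. Otherwise $P$ hangs in a branch $Z$ at the root with the direction of $B$. Then $\Gamma(B)\le\lambda+\tau-\mu(Z)$ and $|P|\le\mu(Z)+1$, while $\tau\le x\le\mu$ by (ii).
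\end{proof}

\section{Rooting a branch in a prescribed set}\label{sec:root}

Call a branch $B$ \emph{rootable} if, whenever $Q\subseteq W\subseteq V(T)$ satisfy
\[
 |W|\ge2|B|-2+K(B)\qquad\text{and}\qquad |Q|\ge|B|+e(B),
\]
there is an embedding of $B$ in $T[W]$ with its root in $Q$. We shall show that every branch of order at most $n/2$ is rootable.

The \emph{debt} $D(\cF)$ of a family $\cF$ of disjoint branches is the least integer $d\ge0$ for which $\cF$ has an ordering $P_1,\ldots,P_k$ with $e(P_j)\le d+\sum_{i>j}|P_i|$ for all $j$. The debt is at most the largest value of $e$ on $\cF$. Listing $\cF$ before $\cG$ gives
\begin{equation}\label{eq:debt}
 D(\cF\cup\cG)\le\max\{D(\cF)-\|\cG\|,\,D(\cG)\}.
\end{equation}

\begin{lemma}\label{lem:complete}
Suppose that a piece $H$ is partly embedded in $T[W]$. Let $\cF$ be a family of unembedded rootable branches contained in $H$, whose fathers are embedded, and assume that
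\begin{equation}\label{eq:room}
 |W|-|H|\ge|P|+K(P)-2\qquad\text{for every }P\in\cF.
\end{equation}
If, for each $P\in\cF$, the image of its father has at least $\|\cF\|+D(\cF)$ free neighbours in $W$ in the direction of $P$, then the embedding extends to all members of $\cF$.
\end{lemma}

\begin{proof}
Embed the members in an order witnessing $D(\cF)$. When $P$ is reached, the image of its father still has $|P|+e(P)$ free neighbours in the required direction. At least $|W|-|H|+|P|\ge2|P|-2+K(P)$ vertices of $W$ are free, so the rootability of $P$ applies.
\end{proof}

Let $H$ be a piece and $W\subseteq V(T)$. The \emph{slack} of $W$ for $H$ is $S=|W|-2|H|+2$. The \emph{out-surplus} of $v\in W$ is its outdegree in $T[W]$ minus $|H|-1$, and the \emph{in-surplus} is defined dually. The two surpluses of a vertex sum to $S-1$. If $v$ is used and exactly $\Pi$ vertices of $H$ are unembedded, then
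\begin{equation}\label{eq:surplus}
 \text{$v$ has at least $\Pi+\sigma$ free out-neighbours in $W$, where $\sigma$ is its out-surplus,}
\end{equation}
and dually.

Let $C^+(H)$ be the out-arborescence formed by the root of $H$ and the cores of the out-branches at the root, and define $C^-(H)$ dually. Let $\cX(H)$ be the family of components of $H-C^-(H)$. These are out-branches, namely the out-branches at the root and the hanging branches of the in-branches at the root. Dually, let $\cY(H)$ be the family of components of $H-C^+(H)$.

\begin{lemma}\label{lem:split}
Let $W$ have slack $S$ for a piece $H$, let $Q\subseteq W$ satisfy $|Q|\ge|H|+e(H)$, and let $\alpha$ be an integer. Let $x^-$ be the total order of the in-branches at the root of $H$. Then one of the following holds.
\begin{enumerate}
\item $C^-(H)$ embeds in the set of vertices of $Q$ with out-surplus at least $\alpha$.
\item $C^+(H)$ embeds in the set of vertices of $Q$ with in-surplus at least $S-\alpha$, and this set has at least $|H|-2x^-$ elements.
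\end{enumerate}
\end{lemma}

\begin{proof}
Let $u^+=\sum(|P|+\gamma(P))$, summed over the out-branches at the root, and let $u^+=1$ if there are none. The out-leaves of $C^+(H)$ are the stubs and the leaves of $A$ in the cores of these branches. By Lemma~\ref{lem:DH}, therefore, $C^+(H)$ embeds in any $u^+$ vertices of $T$. Define $u^-$ dually. Then $u^++u^-\le|H|+e(H)+1$ and $u^-\le\max\{2x^-,1\}$. If (i) fails, at least $|Q|-u^-+1\ge\max\{u^+,|H|-2x^-\}$ vertices of $Q$ have out-surplus below $\alpha$, and these have in-surplus at least $S-\alpha$.
\end{proof}

Assume that the members of $\cX(H)$ and $\cY(H)$ are rootable and satisfy \eqref{eq:room}. By \eqref{eq:surplus} and Lemma~\ref{lem:complete}, outcome (i) yields an embedding of $H$ with its root in $Q$ if $\alpha\ge D(\cX(H))$. Outcome (ii) does so if $S-\alpha\ge D(\cY(H))$. In particular,
\begin{equation}\label{eq:twobins}
 \text{$H$ embeds in $T[W]$ with its root in $Q$ if }\ D(\cX(H))+D(\cY(H))\le S.
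\end{equation}

\begin{proposition}\label{prop:root}
Every branch $B$ with $|B|\le n/2$ is rootable. If it is also nontrivial, then $e(B)\ge1$.
\end{proposition}

\begin{proof}
We use induction on $|B|$. A trivial branch is rootable, so let $|B|\ge2$, and let $b$ be the root of $B$.

\smallskip
\noindent\emph{Claim.} Let $W$ have slack $S$ for $B$, and let $Q\subseteq W$ satisfy $|Q|\ge|B|+e(B)$. Suppose that $S\ge|B|$, or that $e(B)\ge1$ and $S\ge K(B)$. Then $B$ embeds in $T[W]$ with $b$ in $Q$.

\smallskip
The Claim implies the proposition. Indeed, suppose that $e(B)=0$. Replace $B$ by $|B|$ trivial branches with the same father and direction. The new tree has $n$ vertices and fewer non-leaves than $A$, so $T$ contains it. Let $W$ be the complement of the image of $A-B$, and let $Q$ be the set of images of the new leaves. The slack of $W$ for $B$ is $n-|B|\ge|B|$, so the Claim embeds $A$, a contradiction. Hence $e(B)\ge1$, and the Claim says that $B$ is rootable.

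We now prove the Claim. Under either hypothesis $S\ge K(B)$. Thus all branches properly contained in $B$ are rootable by induction, and satisfy \eqref{eq:room} by Lemma~\ref{lem:facts}(iii). Choose $Z\in\cX(B)$ and $P\in\cY(B)$ with $e(Z)$ and $e(P)$ maximum, counting the maximum as $0$ for an empty family. By \eqref{eq:twobins}, we may assume that $e(Z)+e(P)>S$.

A member of $\cX(B)\cup\cY(B)$ either is a branch at $b$ or hangs in one, and its value of $e$ is at most the value of $\kappa$ on that branch at $b$. Since $S\ge K(B)$, both $e(Z)$ and $e(P)$ are positive, and $Z$ and $P$ lie in the same branch at $b$. By duality we may take this to be an out-branch. It is then $Z$ itself, and $P$ hangs in $Z$. By Lemma~\ref{lem:facts}(iv), the father of $P$ is the root $z$ of $Z$. Write $x,y,\tau$ for $x(Z),y(Z),\tau(Z)$, and note that $e(P)\le x$.

\smallskip
\noindent\emph{Case 1: $e(Z)+e(P)\le S+y$.} Here $y>0$. Apply Lemma~\ref{lem:split} with $\alpha=e(Z)$. Outcome (i) finishes the proof, so suppose that $C^+(B)$ is embedded in $Q$ on vertices of in-surplus at least $S-e(Z)\ge0$. Let $v$ be the image of $z$. As long as $P$ is unembedded, \eqref{eq:surplus} allows any other member $P'$ of $\cY(B)$ to be embedded, because $e(P')\le e(P)\le|P|$. If $v$ has in-surplus at least $e(P)$, we finish by embedding $P$ last.

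Otherwise $v$ has out-surplus at least $S-e(P)\ge\kappa(Z)-x$. By Lemma~\ref{lem:facts}(ii), this is at least $\kappa(P')\ge e(P')$ for each out-branch $P'$ at $z$. Release the images of all vertices in these out-branches. First embed the members of $\cY(B)\setminus\{P\}$ that lie outside them. Now $v$ has at least $|P|+y+S-e(Z)\ge|P|+e(P)$ free in-neighbours, so $P$ can be embedded. Finally embed the out-branches at $z$, using the out-surplus of $v$.

\smallskip
\noindent\emph{Case 2: $e(Z)+e(P)>S+y$.} If $e(B)\ge1$, then
\[
 2\le\Gamma(B)\le\gamma(Z)+K(B)-\kappa(Z)\le y+1-x+K(B)-\kappa(Z).
\]
This gives $S+y\ge\kappa(Z)+x\ge e(Z)+e(P)$, which is excluded. Hence $S\ge|B|$. Lemma~\ref{lem:facts}(iv) now gives $y+2\tau\ge e(Z)+e(P)>|B|+y$, so $2\tau>|B|$.

Apply Lemma~\ref{lem:split} with $\alpha=|B|$. Again outcome (i) finishes the proof. Otherwise at least $|B|-2x^-$ vertices of $Q$ have nonnegative in-surplus, where $x^-$ is the total order of the in-branches at $b$. Delete from $B$ these in-branches and the $\tau$ leaves counted by $\tau(Z)$. The remaining tree has order $m=|B|-x^--\tau\ge2$, and $2m-2\le|B|-2x^-$. By the minimality of $n$, it embeds in those vertices of $Q$. Each in-branch at $b$ has order at most $|B|-\tau<\tau$, so by \eqref{eq:surplus} these branches can be packed while the $\tau$ leaves are still unembedded. The $\tau$ leaves are all in-leaves, and \eqref{eq:surplus} allows us to add them last.
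\end{proof}

In the rest of the paper Lemma~\ref{lem:complete} is applied only to branches of order at most $n/2$. For these, \eqref{eq:room} is automatic when $|W|-|H|\ge n-2$, and in particular when $H=A$ and $W=V(T)$.

\section{Starting the embedding in a leg}\label{sec:start}

Fix a centroid $r$ of $A$, so that every branch at $r$ has order at most $n/2$. We call these branches \emph{legs}; there are at least two. Regard $A$, and $A-B$ for a leg $B$, as pieces rooted at $r$. Write $\Gamma=\Gamma(A)$, so that $\Gamma=\Gamma(A-B)+\gamma(B)$.

For a leg $B$, let $E(B)$ be the largest value of $e$ on its hanging branches, or $0$ if it has none. Put $\nu(B)=e(B)+E(B)$. For a family $\cL$ of legs, let $E(\cL)$ be the largest value of $E$ on $\cL$, with $E(\varnothing)=0$. Proposition~\ref{prop:root} and Lemma~\ref{lem:facts} give
\begin{equation}\label{eq:nu}
 \nu(B)\le\lambda(B)+2\tau(B)\le|B|+\tau(B).
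\end{equation}

\begin{lemma}\label{lem:last}
Let $\cL$ be a nonempty family of legs, each of order at most $\ell$. Then either $D(\cL)+E(\cL)\le\ell$, or some $Z\in\cL$ satisfies $D(\cL)\le e(Z)$ and $D(\cL)+E(\cL)\le\nu(Z)$.
\end{lemma}

\begin{proof}
Choose $Z$ with $E(Z)=E(\cL)$. By \eqref{eq:debt}, $D(\cL)\le\max\{\ell-|Z|,e(Z)\}$. Since $E(Z)\le|Z|$, the result follows.
\end{proof}

For a nontrivial leg $B$, define
\[
 a(B)=\begin{cases}x(B)&\text{if }y(B)>0,\\ \tau(B)&\text{if }y(B)=0,\end{cases}
\]
so that $a(B)\ge\tau(B)$. We call $B$ \emph{admissible} if $H=A-B$ embeds in $T[W]$ with $r$ in $Q$ whenever $W$ has slack at least $|B|+a(B)$ for $H$ and $Q\subseteq W$ satisfies $|Q|\ge|H|+e(H)$. For such a set $W$ we have $|W|-|H|\ge n-2$.

Throughout this section $B$ is a nontrivial leg with root $b$, and $H=A-B$. The other legs with the direction of $B$ form the family $\cP$, and the legs with the opposite direction form the family $\cO$. Put $p=\|\cP\|$ and $q=\|\cO\|$, so that $|H|=1+p+q$. We abbreviate $x(B),y(B),\tau(B)$ to $x,y,\tau$, and note that $|H|=t-x-y$. In the proofs we assume, by duality, that $B$ is an out-branch.

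\begin{lemma}\label{lem:admissible}
Let $S_0=|B|+a(B)$. Then $B$ is admissible under either of the following conditions.
\begin{enumerate}
\item $\cO=\varnothing$ and $D(\cP)+E(\cP)\le S_0$.
\item Every leg in $\cP$ has order at most $\min\{S_0,q\}$, and we have $D(\cO)\le S_0$ and $D(\cO)+E(\cO)\le S_0+2p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W$ and $Q$ be as in the definition, and let $S\ge S_0$ be the slack. Under (i) we have $\cX(H)=\cP$ and $D(\cY(H))\le E(\cP)$, so \eqref{eq:twobins} applies.

Assume (ii), and let $\ell$ be the largest order of a leg in $\cP$, or $0$ if there is none. Apply Lemma~\ref{lem:split} with $\alpha=\max\{E(\cO)-p,\,p\}$. By \eqref{eq:debt} we have $\alpha\ge D(\cX(H))$, so we may assume that outcome (ii) holds. Let $Q'$ be the set described there. The hypotheses give $S-\alpha+p\ge D(\cO)$.

Suppose that some $v\in Q'$ has at least $p+\ell$ out-neighbours in $W$. Send $r$ to $v$ and pack $\cP$. No in-neighbour of $v$ has been used, and $v$ has at least $p+q+S-\alpha\ge q+D(\cO)$ in-neighbours in $W$. Lemma~\ref{lem:complete} therefore embeds $\cO$.

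Otherwise every vertex of $Q'$ has out-surplus at most $\ell-1-q$, and hence in-surplus at least $S+q-\ell\ge q$. By \eqref{eq:debt}, $D(\cY(H))\le\max\{\ell-q,D(\cO)\}\le q$. Thus the embedding of $C^+(H)$ in $Q'$ extends to $H$.
\end{proof}

The next two lemmas show that an admissible leg forces $\Gamma(H)$ to be large, since otherwise an embedding of $A$ could be started in that leg.

\begin{lemma}\label{lem:startmixed}
If $B$ is admissible and $y>0$, then $\Gamma(H)\ge2x+2$.
\end{lemma}

\begin{proof}
Note that $2x+2y\le n-2<t$. Suppose first that at least $2(t-y)$ vertices of $T$ have outdegree at least $t+y-x$. Delete from $A$ the out-branches at $b$. By the minimality of $n$, the remaining tree, of order $t+1-y$, embeds in these vertices. Let $v$ be the image of $b$. Of the $t-1+y$ free vertices, fewer than $2y$ are out-neighbours of $v$, since otherwise we could pack the deleted branches. So $v$ has at least $t-y\ge2x$ free in-neighbours. Pack the in-branches of $B$ at $b$ into these vertices, and release their old images. At most $t-y-x$ out-neighbours of $v$ are now used, so at least $2y$ are free. Packing the deleted branches embeds $A$, a contradiction.

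Hence more than $2y$ vertices have outdegree less than $t+y-x$, and so indegree at least $t+x-y$. Embed $b$ and its out-branches in these vertices, and again let $v$ be the image of $b$. If $v$ has fewer than $t+x-y$ free in-neighbours, then it has at least $t-x\ge2y$ free out-neighbours. In that event pack the out-branches into these vertices and release their old images, after which every in-neighbour of $v$ is free. In either case $v$ now has at least $t+x-y=|H|+2x$ free in-neighbours.

The set of free vertices has order $2t-1-y$, so its slack for $H$ is $|B|+x$. If $\Gamma(H)\le2x+1$, then $e(H)\le2x$, and admissibility embeds $H$ with $r$ at an in-neighbour of $v$. At least $2x$ in-neighbours of $v$ remain free, and we pack the in-branches of $B$ at $b$. This embeds $A$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:startsink}
If $B$ is admissible and $y=0$, then $\Gamma(H)\ge\tau+2$. Suppose in addition that $q\ge|B|-e(B)$ and that every leg in $\cP$ has order at most $q$. Then either $\Gamma(H)\ge x+K(B)+2$, or
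\begin{equation}\label{eq:exception}
 p>e(B),\qquad D(\cO)>\tau+p,\qquad \sum_{P\in\cO}\gamma(P)<\tau-e(B).
\end{equation}
\end{lemma}

\begin{proof}
All branches of $B$ at $b$ are in-branches. Let $\mu^*$ be the sum of their values of $\mu$, and write $K=K(B)$. Then $K=\tau+\mu^*\le x$ and $e(B)=\tau-\mu^*-1\ge1$. In particular, $2\mu^*\le|B|-e(B)$.

Both assertions hold if $\Gamma(H)\ge x+K+2$, so assume that $e(H)\le x+K$. Suppose that some vertex $v$ has indegree at least $t+K=|H|+x+K$, and send $b$ to $v$. The slack of $V(T)\setminus\{v\}$ for $H$ is $|B|+x$, so $H$ embeds with $r$ at an in-neighbour of $v$. There remain $x+K$ free in-neighbours of $v$. The branches of $B$ at $b$ have debt at most $K$, so Lemma~\ref{lem:complete} embeds them, a contradiction. Thus every vertex of $T$ has outdegree at least $t-K$. Consequently,
\begin{equation}\label{eq:bounded}
 \text{while $\Pi$ vertices of $A$ are unembedded, each used vertex has at least $\Pi-K$ free out-neighbours.}
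\end{equation}

Send $b$ to $v_{2t}$. By \emph{preparing} $B$ we mean sweeping to the left all non-leaf vertices in the cores of the branches of $B$ at $b$, and then packing the hanging branches of these branches. This embeds all of $B$ except $\tau$ leaves whose fathers are swept. It is possible whenever at least $2\mu^*$ vertices of $H$ are unembedded. Indeed, by \eqref{eq:bounded}, the father of a hanging branch $P$ then has at least $|P|+\tau+2\mu^*-K=|P|+\mu^*$ free out-neighbours, and $|P|\le\mu^*+1$. The $\tau$ postponed leaves can be added at any later time by Lemma~\ref{lem:sweep}.

Suppose that $\Gamma(H)\le\tau+1$. Since $|H|\ge|B|\ge2\mu^*$, we can prepare $B$. The free vertices then have slack $|B|+\tau$ for $H$. At least $t-(x-\tau)=|H|+\tau$ of them are in-neighbours of $v_{2t}$. Admissibility embeds $H$, and adding the postponed leaves embeds $A$. This contradiction proves the first assertion.

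Now assume the additional hypotheses, and start again with only $b$ embedded, at $v_{2t}$. Sweep $r$ to the left, to $v_{2t-1}$. Pack the legs in $\cP$; this is possible because \eqref{eq:bounded} supplies $|P|+x+q-K\ge2|P|$ free out-neighbours for each such leg $P$. Then prepare $B$, which is possible because $q\ge2\mu^*$. Only $\cO$ and the $\tau$ postponed leaves remain.

The vertex $v_{2t-1}$ has at least $t-1$ in-neighbours, of which at most $x-\tau$ are used. So at least $p+q+\tau$ are free. If $D(\cO)\le\tau+p$, Lemma~\ref{lem:complete} embeds $\cO$, and hence $A$. Therefore $D(\cO)>\tau+p$.

Let $\lambda_{\cO}$ and $\mu_{\cO}$ be the sums of $\lambda$ and $\mu$ over $\cO$, and suppose that $\lambda_{\cO}-\mu_{\cO}\ge\mu^*$. Sweep to the left the non-leaf vertices in the cores of the legs in $\cO$. By \eqref{eq:bounded}, the father of each of their hanging branches $P$ has at least $|P|+\tau+\lambda_{\cO}-K\ge|P|+\mu_{\cO}$ free out-neighbours when $P$ is reached. So all these branches can be packed. Sweeping the remaining leaves embeds $A$, a contradiction. Therefore $\sum_{P\in\cO}\gamma(P)<\mu^*<\tau-e(B)$. Finally,
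\[
 p\ge\sum_{P\in\cP}\gamma(P)>\Gamma(H)-\mu^*>\tau-\mu^*>e(B),
\]
which completes \eqref{eq:exception}.
\end{proof}

\begin{corollary}\label{cor:start}
Suppose that $B$ satisfies the conditions of Lemma~\textup{\ref{lem:admissible}(ii)} and that $q\ge|B|-e(B)$. Then either \eqref{eq:exception} holds, or
\begin{equation}\label{eq:good}
 \Gamma\ge e(B)\qquad\text{and}\qquad\Gamma+\kappa(B)\ge\nu(B).
\end{equation}
\end{corollary}

\begin{proof}
The leg $B$ is admissible. If $y>0$, Lemma~\ref{lem:startmixed} gives $\Gamma\ge\gamma(B)+2x$. By Lemma~\ref{lem:facts}(iii) this is at least $e(B)$, and by \eqref{eq:nu} we have $\Gamma+\kappa(B)\ge2\lambda(B)+2x\ge\nu(B)$.

If $y=0$, then $\gamma(B)=1-x$ and $\kappa(B)=x-1$. Unless \eqref{eq:exception} holds, Lemma~\ref{lem:startsink} gives $\Gamma>K(B)\ge e(B)$ and $\Gamma+\kappa(B)\ge x+K(B)\ge2\tau\ge\nu(B)$.
\end{proof}

\section{Legs in one direction}\label{sec:source}

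\begin{proposition}\label{prop:source}
The centroid $r$ has both an in-neighbour and an out-neighbour in $A$.
\end{proposition}

\begin{proof}
Suppose not. By duality, all legs are out-branches. Let $D$ be the debt of the family of all legs. By Lemma~\ref{lem:complete}, no vertex of $T$ has outdegree at least $t+D$. Since $v_1$ has outdegree at least $t$, we have $D\ge1$, so some leg is nontrivial. Moreover, every vertex has indegree at least $t-D$. Hence
\begin{equation}\label{eq:bounded2}
 \text{while $\Pi$ vertices of $A$ are unembedded, each used vertex has at least $\Pi-D$ free in-neighbours.}
\end{equation}

Choose a leg $B$ maximising $|B|+\tau(B)$. It is nontrivial, and we use the notation of Section~\ref{sec:start} for it. Lemma~\ref{lem:last} and \eqref{eq:nu} give $D(\cP)+E(\cP)\le|B|+\tau$, so $B$ is admissible by Lemma~\ref{lem:admissible}(i). Let $\lambda_{\cP}$ and $\mu_{\cP}$ be the sums of $\lambda$ and $\mu$ over $\cP$. Since $\Gamma(H)=\lambda_{\cP}-\mu_{\cP}$, Lemmas~\ref{lem:startmixed} and~\ref{lem:startsink} give
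\begin{equation}\label{eq:manyleaves}
 \lambda_{\cP}>\mu_{\cP}+2x\quad\text{if }y>0,\qquad\qquad \lambda_{\cP}>\mu_{\cP}+\tau\quad\text{if }y=0.
\end{equation}
By \eqref{eq:debt},
\begin{equation}\label{eq:Dsource}
 D\le\max\{D(\cP)-|B|,\,e(B)\}.
\end{equation}
As $D(\cP)\le|B|+\tau\le2|B|$, it follows that $D\le|B|$.

Send $r$ to $v_1$ and sweep to the right the non-leaf vertices in the cores of the legs in $\cP$. Then pack the hanging branches of these legs. This is possible because, by \eqref{eq:bounded2}, the father of such a branch $P$ has at least $|P|+\lambda_{\cP}+|B|-D\ge|P|+\mu_{\cP}$ free in-neighbours. What remains is $B$ together with $\lambda_{\cP}$ leaves whose fathers are swept.

The vertex $v_1$ has at least $|B|+\lambda_{\cP}$ free out-neighbours. If $e(B)\le\lambda_{\cP}$, we embed $B$ by Lemma~\ref{lem:complete} and then sweep the leaves, a contradiction. Hence $e(B)>\lambda_{\cP}$. If $y=0$, then $e(B)\le\tau$, contrary to \eqref{eq:manyleaves}; so $y>0$. Also,
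\[
 D(\cP)\le\lambda_{\cP}+\mu_{\cP}\le2\lambda_{\cP}\le e(B)+|B|,
\]
so \eqref{eq:Dsource} improves to $D\le e(B)$.

Now sweep the non-leaf vertices of $C(B)$ as well. Lemma~\ref{lem:facts}(iii) and (iv) show that each hanging branch $P$ of $B$ satisfies $e(B)+|P|\le\lambda(B)+2x\le\lambda(B)+\lambda_{\cP}$. By \eqref{eq:bounded2}, when $P$ is reached its father has at least $|P|+\lambda_{\cP}+\lambda(B)-e(B)\ge2|P|$ free in-neighbours. So these branches can be packed too. Sweeping the remaining leaves embeds $A$, a contradiction.
\end{proof}

\section{Legs in both directions}\label{sec:mixed}

Let $\cL^+$ and $\cL^-$ be the families of out-legs and in-legs. Both are nonempty by Proposition~\ref{prop:source}. Put
\[
 t^\pm=\|\cL^\pm\|,\qquad D^\pm=D(\cL^\pm),\qquad E^\pm=E(\cL^\pm),\qquad \kappa^\pm=\sum_{P\in\cL^\pm}\kappa(P),
\]
so that $t^++t^-=t$ and $D^\pm\le\kappa^\pm\le t^\pm$. Let $B$ be a largest leg; by duality we may assume that $B\in\cL^+$. Let $B'$ be a largest leg in $\cL^-$. Write
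\[
 g=|B|,\qquad o=t^+-g,\qquad o'=t^--|B'|.
\]
Since $g\le n/2$, we have $t^-+o=t-g\ge g-1$. By \eqref{eq:debt},
\begin{equation}\label{eq:Dpm}
 D^+\le\max\{e(B)-o,\,o\},\qquad D^-\le\max\{e(B')-o',\,o'\}.
\end{equation}

We first show that the debts must be large. We then show, by sweeping in both directions, that $\Gamma$ must be small. The results of Section~\ref{sec:start} will make these two conclusions incompatible.

\begin{lemma}\label{lem:balanced}
If $D^++D^-\le t-g$, then some vertex of $T$ has outdegree at least $t^++D^+$ and indegree at least $t^-+D^-$.
\end{lemma}

\begin{proof}
Suppose that $2t^-$ vertices have indegree less than $t^-+D^-$, and hence outdegree at least $t+t^+-D^-$. By the minimality of $n$, we can embed $r$ and the in-legs in these vertices. Let $v$ be the image of $r$. By Lemma~\ref{lem:complete}, fewer than $t^++D^+$ of the $t+t^+-1$ free vertices are out-neighbours of $v$. So $v$ has at least $t-D^+\ge t^-=o'+|B'|$ free in-neighbours. Pack the in-legs other than $B'$ into these vertices, and release their old images. Now at most $g$ out-neighbours of $v$ are used, so at least $t+t^+-D^--g\ge t^++D^+$ are free. Lemma~\ref{lem:complete} embeds $A$, a contradiction.

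Thus fewer than $2t^-$ vertices have indegree less than $t^-+D^-$. The only property of $g$ used here is that it bounds the order of every leg. The dual argument therefore shows that fewer than $2t^+$ vertices have outdegree less than $t^++D^+$. Since $|T|=2t^++2t^-$, some vertex is of neither kind.
\end{proof}

\begin{lemma}\label{lem:large}
We have
\begin{gather}
 D^+\le e(B)-o,\qquad e(B)>2o+o',\label{eq:R0}\\
 \kappa^-+e(B)\ge t^+,\qquad \kappa^++D^-\ge t^-.\label{eq:R1}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{eq:Dpm}, both inequalities in \eqref{eq:R0} follow once we know that $D^+>o+o'$.

Suppose first that $D^++D^->t-g=t^-+o$. Since $D^-\le|B'|$, we have $D^+>o+o'$, which gives \eqref{eq:R0}. Moreover,
\[
 \kappa^-+e(B)\ge D^-+D^++o>t-g+o\ge t^+-1,\qquad \kappa^++D^-\ge D^++D^->t^-.
\]

Otherwise take a vertex $v$ as in Lemma~\ref{lem:balanced} and send $r$ to $v$. Reserve $t^++D^+$ out-neighbours of $v$, and let $W$ be the complement of the reserved set. For the piece formed by $r$ and the in-legs, the left side of \eqref{eq:room} equals $t-1-D^+$. If \eqref{eq:room} held for every in-leg, Lemma~\ref{lem:complete} would embed the in-legs in $W$. A second application, in all of $T$, would then embed the out-legs. So some in-leg $P$ has $|P|+K(P)+D^+\ge t+2$. This implies $2|P|>t^-$, and hence $P=B'$. The dual argument applies to the out-legs, and we obtain
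\[
 |B'|+K(B')+D^+\ge t+2,\qquad g+K(B)+D^-\ge t+2.
\]
The first inequality reads $K(B')+D^+\ge t^++o'+2$. As $K(B')<g$, it gives $D^+>o+o'$ and hence \eqref{eq:R0}. It also gives $\kappa^-+e(B)\ge K(B')-1+D^+\ge t^+$. The second inequality gives $\kappa^++D^-\ge K(B)-1+D^-\ge t^-$.
\end{proof}

\begin{lemma}\label{lem:twosided}
Either $\kappa^-+\Gamma<t^+$ or $\kappa^++\Gamma<t^-$.
\end{lemma}

\begin{proof}
For the out-legs, let $c^+$ be the total order of the cores, and let $\lambda^+$ be the sum of $\lambda$. Let $h^+$ be the number of core vertices with a child in the core. Let $k^+$ be the number of hanging branches of out-legs, and $M^+$ their total order. Define $c^-,\lambda^-,h^-,k^-,M^-$ dually. The definitions give
\[
 t^+-\sum_{P\in\cL^+}\gamma(P)=h^++2M^+,\qquad \kappa^-+\sum_{P\in\cL^-}\gamma(P)=2\lambda^-,
\]
together with the dual identities. So if the lemma fails, then
\begin{equation}\label{eq:cross}
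 2\lambda^-\ge h^++2M^+\qquad\text{and}\qquad 2\lambda^+\ge h^-+2M^-.
\end{equation}

Put $\ell^-=c^-+M^+$ and $\ell^+=c^++M^-$, so that $\ell^-+\ell^+=t$. Send $r$ to $v_i$, where $i=2\ell^-$. Let $L$ and $R$ be the sets of vertices to the left and right of $v_i$; then $|L|=2\ell^--1$ and $|R|=2\ell^+$. We shall place the cores of the in-legs and the hanging branches of the out-legs in $L$, and the other $\ell^+$ vertices of $A-r$ in $R$.

If $k^+>0$, take the union of the paths from $r$ to the fathers of the hanging branches of the out-legs. This is an out-arborescence containing no leaf of $A$. It has at most $k^+$ out-leaves, and at most $\min\{c^+,h^++k^+\}$ vertices other than $r$. Sweep it to the right by Lemma~\ref{lem:DH}. The interval required has at most $2c^+-1\le|R|$ vertices after $v_i$, and every image $v_j$ satisfies $j-i\le h^++2k^+-1$. Do the dual on the left.

Next pack the hanging branches of the out-legs into $L$, one at a time. Let $P$ be the current branch and $v_j$ the image of its father. The number of in-neighbours of $v_j$ in $L$ is at least
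\[
 \frac{j-1}{2}-(j-i)=\frac{|L|-(j-i)}{2}\ge\ell^--\frac{h^+}{2}-k^+.
\]
At most $\ell^--\lambda^--|P|$ vertices of $L$ are used. By \eqref{eq:cross}, the number of free in-neighbours of $v_j$ in $L$ is therefore at least
\[
 |P|+\lambda^--\frac{h^+}{2}-k^+\ge|P|+M^+-k^+\ge2|P|-1.
\]
So $P$ can be packed into $L$. Dually, the hanging branches of the in-legs can be packed into $R$.

Finally, sweep the remaining core vertices of the out-legs to the right and those of the in-legs to the left. Before each step to the right, at most $\ell^+-1<|R|/2$ vertices of $R$ are used. Before each step to the left, at most $\ell^--1<|L|/2$ vertices of $L$ are used. By Lemma~\ref{lem:sweep} every step succeeds. This embeds $A$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{eq:R0}, the leg $B$ is nontrivial. We first note that
\begin{equation}\label{eq:outnested}
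 D^++E^+\le\nu(B)\le g+a(B).
\end{equation}
The first inequality follows from $D^+\le e(B)-o$ and $E^+\le\max\{E(B),o\}$, and the second from \eqref{eq:nu}.

\smallskip
\noindent\emph{Case 1: $D^-+E^-\le g+a(B)+2o$.} We apply Corollary~\ref{cor:start} to $B$, for which $p=o$ and $q=t^-$. Since $g>e(B)\ge2o+1$, we have $t^-\ge g-1-o\ge\max\{o,\,g-e(B)\}$. Also $o\le g$ and $D^-\le g$. Thus all hypotheses of the corollary hold. The alternative \eqref{eq:exception} would give $o>e(B)$, so
\[
 \Gamma\ge e(B)\qquad\text{and}\qquad\Gamma+\kappa^+\ge\nu(B).
\]
By \eqref{eq:R1} we have $\kappa^-+\Gamma\ge t^+$, and Lemma~\ref{lem:twosided} then gives $\kappa^++\Gamma<t^-$. Comparing this with \eqref{eq:R1}, we find that $D^->\Gamma\ge e(B)>o'$. Hence \eqref{eq:Dpm} yields
\begin{equation}\label{eq:smallGamma}
 0<\Gamma<e(B')-o'.
\end{equation}

In particular $B'$ is nontrivial. We apply Corollary~\ref{cor:start} to $B'$, for which $p=o'$ and $q=t^+\ge|B'|$. Every in-leg has order at most $|B'|$. Furthermore, $D^+\le e(B)\le\Gamma<|B'|$, and by \eqref{eq:outnested},
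\[
 D^++E^+\le\nu(B)\le\kappa^++\Gamma<t^-=|B'|+o'.
\]
So the hypotheses hold. The corollary gives $o'>e(B')$ or $\Gamma\ge e(B')$, and both contradict \eqref{eq:smallGamma}.

\smallskip
\noindent\emph{Case 2: $D^-+E^->g+a(B)+2o$.} By Lemma~\ref{lem:last}, there is an in-leg $Z$ with
\begin{equation}\label{eq:Z}
 D^-\le e(Z)\qquad\text{and}\qquad\nu(Z)>g+a(B)+2o.
\end{equation}
This leg is nontrivial, and $|Z|+a(Z)>g+a(B)$ by \eqref{eq:nu}. Every leg has order at most $g\le t^+$. Together with \eqref{eq:outnested}, this shows that Corollary~\ref{cor:start} applies to $Z$.

If \eqref{eq:good} holds for $Z$, then $\kappa^-+\Gamma\ge\nu(Z)>t^+$. Also $\kappa^++\Gamma\ge\kappa^++D^-\ge t^-$, by \eqref{eq:Z} and \eqref{eq:R1}. This contradicts Lemma~\ref{lem:twosided}. Hence \eqref{eq:exception} holds for $Z$. Using \eqref{eq:R0}, and the fact that the out-legs other than $B$ contribute at least $-o$ to the sum of $\gamma$, we obtain
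\[
 e(B)\ge D^++o>\tau(Z)+e(Z)+o,\qquad \gamma(B)<\tau(Z)-e(Z)+o.
\]
If $y(B)=0$, then $a(B)=\tau(B)\ge e(B)>e(Z)$. If $y(B)>0$, then Lemma~\ref{lem:facts}(iii) gives $2a(B)=2x(B)\ge e(B)-\gamma(B)>2e(Z)$. In both cases $e(Z)<a(B)$. But then $\nu(Z)=e(Z)+E(Z)<a(B)+g$, contrary to \eqref{eq:Z}.

\smallskip
Both cases are impossible, so no counterexample exists.
\end{proof}

\section{Concluding remarks}

Havet and Thomass\'e proposed the stronger conjecture that $n+k-1$ vertices suffice for a tree with $n$ vertices and $k$ leaves; see~\cite{DH}. Our argument does not reach this. It repeatedly uses the fact that each vertex of a tournament of order $2n-2$ has outdegree or indegree at least $n-1$, and this fails in smaller tournaments. Lemma~\ref{lem:split} may still be useful there, since it charges only one extra vertex for each leaf of the two arborescences at the root.

Burr~\cite{Burr} conjectured that every digraph of chromatic number $2n-2$ contains every oriented tree on $n$ vertices; see~\cite{FLC} for recent progress. Theorem~\ref{thm:main} settles the case in which the underlying graph is complete. The main obstacle to extending the proof is the packing step, because a large neighbourhood in a general digraph may have small chromatic number.

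\end{document}
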